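# Boundedness of rationally connected log terminal pairs of bounded canonical degree

Claude

*Autonomous unpublished manuscript*

## §1 Introduction and statement of results

Most boundedness theorems begin by fixing the sign of the canonical class. When the sign is negative, very little else needs to be fixed. Smooth Fano varieties of given dimension are bounded [KMM], and the main theorem of McKernan's paper [M] says that so are kawamata log terminal Fano pairs of given dimension and Cartier index.

Fano varieties are rationally connected, and [KMM] proceeds by joining two general points with a rational curve of bounded degree. We show that for rationally connected varieties neither the sign nor the index matters. It is enough to bound the log discrepancies from below and the canonical class from above, and the upper bound need only be measured on one connecting rational curve. We work over $\mathbb C$.

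**1.1 Definition.** A **log pair** $(X,\Delta)$ is a normal variety with an effective $\mathbb R$-divisor such that $K_X+\Delta$ is $\mathbb R$-Cartier. It is **$\epsilon$-lc** if every prime divisor over $X$ has log discrepancy at least $\epsilon$.

A projective variety is **connected by rational curves of $N$-degree at most $d$** if there is an irreducible family of rational curves $C$, with $N\cdot C\le d$, whose members join two general points.

**1.2 Theorem.** *Fix an integer $n$ and positive real numbers $\epsilon$ and $d$. There is an integer $r$ with the following property. Suppose that*

1. *$X$ is projective of dimension $n$,*
2. *$(X,\Delta)$ is $\epsilon$-lc,*
3. *$N$ is a nef $\mathbb R$-divisor such that $N-(K_X+\Delta)$ is nef, and*
4. *$X$ is connected by rational curves of $N$-degree at most $d$.*

*Then there is a very ample divisor $H$ with $H^n\le r$ and $H-N$ ample. In particular the varieties $X$ are bounded. So are the pairs $(X,\operatorname{Supp}\Delta)$, if the nonzero coefficients of $\Delta$ are bounded away from zero.*

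The divisor $N$ need not be big, and nothing is assumed about its denominators. The criterion is necessary as well as sufficient: the rationally connected klt fibres of a projective $\mathbb Q$-Gorenstein family of finite type satisfy (1–4) for some $\epsilon$ and $d$, with $\Delta=0$ and $N$ sufficiently ample. Cones over rational normal curves show that $\epsilon$ must be fixed, and Hirzebruch surfaces show that $d$ must be fixed.

The case $N=0$ is a conjecture of McKernan and Prokhorov [MP].

**1.3 Corollary.** *The rationally connected projective varieties of dimension $n$ which carry an $\epsilon$-lc pair with $-(K_X+\Delta)$ nef are bounded.*

This contains the main theorem of [M]. The case $N=K_X+\Delta$ has the opposite sign, and it applies in every Kodaira dimension.

**1.4 Corollary.** *The projective varieties of dimension $n$ which carry an $\epsilon$-lc pair with $K_X+\Delta$ nef, and which are connected by rational curves of $(K_X+\Delta)$-degree at most $d$, are bounded. In particular the minimal models of a rationally connected projective klt pair form a bounded family.*

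Much has been proved since [M]. Hacon, McKernan and Xu [HMX1] gave another proof of its main theorem. Birkar [B1] replaced the index by a lower bound on log discrepancies, and Bie, Du and Yu [BDY] found the optimal order of the anticanonical degree in $\epsilon$. For nef $-(K_X+\Delta)$, Alexeev [A] treated surfaces and Birkar [B3] proved (1.3) up to isomorphism in codimension one. F. Xu [X] proved that rationally connected klt Calabi–Yau pairs of fixed index are bounded, assuming the existence of good minimal models. For ample $K_X+\Delta$, the boundedness theorem of [HMX2] fixes the volume and takes coefficients from a DCC set. As far as we know, (1.2) is new even when $N=K_X+\Delta$ is ample.

That case implies all the others. For the induction we prove it in a more precise form.

**1.5 Definition.** Let $P$ be an ample $\mathbb Q$-divisor on a normal projective variety $Z$. We say that $(Z,P)$ is **$r$-tame** if there are a very ample divisor $A$ with $A^{\dim Z}\le r$, pseudo-effective Cartier divisors $N_1,\dots,N_r$ with $A\pm N_i$ very ample, and rational numbers $\beta_i\in[0,r]$, such that $P\sim_{\mathbb Q}\sum\beta_iN_i$.

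**1.6 Theorem.** *Fix $n$, $\epsilon$ and $d$. There is an integer $r$ with the following property. Let $(X,\Delta)$ be a projective $\epsilon$-lc pair of dimension $n$, with $\Delta$ rational and $K_X+\Delta$ ample. If $X$ is connected by rational curves of $(K_X+\Delta)$-degree at most $d$, then $(X,K_X+\Delta)$ is $r$-tame.*

The main results that we quote are stated in §2. They include Birkar's theorems on Fano type fibrations, so we do not obtain a new proof of [B1]. One of them, (2.3), is taken from the recent preprint [O], and it enters through (4.1). We do not use abundance. We do not know whether the curves in (1.2.4) may be allowed arbitrary genus when $X$ is rationally connected.

**Sketch of Proof of (1.6).** It helps to think of a plane blown up at many points. As $s$ decreases from $1$, the minimal model of $K_X+s\Delta$ contracts more and more curves. At the pseudo-effective threshold $s_0$ it becomes a Fano type fibration. The rational curves bound $s_0$ from below, and the base is tame by induction. We then climb back from $s_0$ to $1$.

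The first task is to climb in boundedly many steps. This requires a comparison of log discrepancies, proved in §3.

The second task is to show that one step preserves tameness. In a sequence of counterexamples the classes may approach the boundary of the pseudo-effective cone, where [BCHM] does not apply. We show in §5 that there are still only finitely many models there. If the Cartier indices of these models were unbounded, then by the local result of §4 asymptotic orders of vanishing would accumulate at uncountably many values, and an argument with jets rules this out. In §6 we carry the finiteness from the generic fibre of a family to its closed fibres.

## §2 Known results and asymptotic orders of vanishing

We follow [KM] and [L], and use [BCHM] freely. From now on $\epsilon\le 1/2$ is rational. Boundaries are rational except in (2.5) and §5.

A **valuation** is a positive rational multiple $v=q\operatorname{ord}_E$ of a divisorial valuation, and it is **integral** if $q\in\mathbb Z$. We write $a_{X,\Delta}(v)$ for the log discrepancy, extended by homogeneity, and $a_X$ when $\Delta=0$.

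**2.1 Theorem** ([B2]; see also [X, 2.4]). *Fix $n$, $r$ and $\epsilon$. Let $(X,\Delta)$ be a $\mathbb Q$-factorial projective $\epsilon$-lc pair of dimension $n$. Let $f\colon X\to Z$ be a contraction with $-K_X$ big over $Z$ and $K_X+\Delta\sim_{\mathbb Q}f^*P$. Suppose that $A$ is very ample on $Z$, $A^{\dim Z}\le r$ and $A-P$ is ample. Then there is a very ample divisor $H$ with $H^n$ bounded and with $H-f^*A$ and $H+K_X$ ample.*

To get this form, apply Birkar's log boundedness to $\Delta+\frac12f^*A_1$, with $A_1\in|A|$ general. This gives a very ample $H_0$ with $H_0^n$ and $H_0^{n-1}\cdot f^*A$ bounded. Take $H=(2n+1)H_0+f^*A$.

**2.2 Theorem** ([B3, 1.1]). *Given $n$ and $\epsilon$ there is $\delta>0$ with the following property. Let $(X,\Delta)$ be a projective $\epsilon$-lc pair of dimension $n$, and let $f\colon X\to Z$ be a contraction with $-K_X$ big over $Z$ and $K_X+\Delta\sim_{\mathbb Q}f^*P$. For every ample $\mathbb Q$-divisor $H$ there is a $\delta$-lc pair with $K_Z+\Delta_Z\sim_{\mathbb Q}P+H$.*

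**2.3 Theorem** ([O], main theorem for the identity contraction). *Given $n$ and $\epsilon$ there is $\tau>0$ with the following property. If $(X,\Delta)$ is $\epsilon$-lc of positive dimension at most $n$, then near any closed point $x$ there is an effective Cartier divisor $D\ni x$ with $(X,\Delta+\tau D)$ log canonical.*

**2.4 Theorem** ([FH, 1.2]). *Let $(X,\Delta)$ be a projective log pair, not necessarily log canonical. Let $W$ be a log canonical centre, with normalisation $W^\nu$, and let $H$ be an ample $\mathbb Q$-divisor. Then there is a log pair with $K_{W^\nu}+\Gamma\sim_{\mathbb Q}(K_X+\Delta+H)|_{W^\nu}$, whose non-klt locus maps into the union of the non-lc locus of $(X,\Delta)$ and the log canonical centres strictly contained in $W$.*

Here a pair is log canonical at the generic point of a log canonical centre, by definition. In (2.2) and (2.4) the references give a moduli part which is nef on a resolution. We have used $H$ to absorb it into the boundary.

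For a pseudo-effective $\mathbb R$-Cartier divisor $D$, let $\sigma_v(D)$ be Nakayama's asymptotic order of vanishing [N]. It is homogeneous, convex and lower semicontinuous in $D$. It vanishes for all $v$ exactly when $D$ is nef.

Let $V\dashrightarrow W$ be a birational contraction of $\mathbb Q$-factorial projective varieties, and write $D_W$ for the pushforward of $D$. The function $\phi_v(D)=v(D)-v(D_W)$ is linear and vanishes on principal divisors, and $\phi_v(K_V)=a_W(v)-a_V(v)$. Comparing effective representatives and passing to the limit gives
$$\sigma_v(D)\ge\phi_v(D)+\sigma_v(D_W).\tag{$*$}$$
Equality holds if $\phi_v(D)\ge0$ for all $v$. We call $W$ a **nef model** of $D$ if $D_W$ is nef and $\phi_v(D)\ge0$ for all $v$. Equivalently, $\phi_v(D)=\sigma_v(D)$ for all $v$.

The ideals in the next lemma are the diminished multiplier ideals of Hacon and Lehmann; see [Ki].

**2.5 Lemma.** *Let $V$ be a projective klt variety of dimension $n$, let $\pi\colon Y\to V$ be a resolution, let $A$ be very ample on $Y$, and let $L$ be pseudo-effective on $V$. For each $m\ge1$ there is a nonzero ideal $\mathfrak a_m$ on $Y$ such that:*

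1. *$\mathcal O_Y(M)\otimes\mathfrak a_m$ is globally generated whenever $M$ is integral and $M-m\pi^*L-K_Y-nA$ is ample.*
2. *For some $\delta>0$ and all $v$,*
$$\sigma_v(L)-a_Y(v)/m\le v(\mathfrak a_m)/m\le\sigma_v(\pi^*L+\delta A)\le\sigma_v(L).$$

*Moreover:*

3. *If $c>0$ and $\sigma_v(L)\le(1-c)a_V(v)$ for all $v$, then for every ample $\mathbb R$-divisor $H$ there is a klt pair $(V,\Gamma)$ with $\Gamma\sim_{\mathbb R}L+H$.*

*Proof.* Choose $\mathbb Q$-divisors $L_k\to\pi^*L$ with $L_k-L_{k+1}$ ample. The ideals $J_k=\mathcal J(\|mL_k\|)$ decrease. By Nadel vanishing, $\mathcal O_Y(M)\otimes J_k$ is globally generated for $k\gg0$. As $H^0(Y,M)$ has finite dimension, the $J_k$ stabilise, and we let $\mathfrak a_m$ be their limit. The definition of $J_k$ and subadditivity give
$$m\sigma_v(L_k)-a_Y(v)\le v(J_k)\le m\sigma_v(L_k).$$
This proves (1) and (2).

For (3), put $M_m=\lceil m\pi^*L\rceil+kA$, with $k$ fixed and so large that (1) applies. Write $\pi^*H$ as an ample divisor plus an effective divisor $E$. For fixed $b\gg0$ and all $m>b$, the class $\pi^*(L+H)-\frac1mM_m-\frac bmE$ is ample. Add general representatives of this class and of $\frac1mM_m$ to $\frac bmE$, and push forward. The resulting pair is klt for $m\gg0$. ∎

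As $V$ is klt, $a_V$ and $a_Y$ are comparable. So (2) with $m=1$ shows that $\sigma_v(L)/a_V(v)$ is bounded.

## §3 Comparison of log discrepancies

We need a version of Birkar's bounds on thresholds and multiplicities [B1, B3] which allows negative coefficients and controls only the total degree. Other comparisons with negative coefficients appear in [BDY] and [CL]. We give a direct proof.

Let $K_n=\mathbb C(x_1,\dots,x_n)$. The prime divisors of $\mathbb P^n$, weighted by degree, satisfy a product formula. Let $\operatorname{ht}$ be the absolute Weil height, extended by homogeneity to $\overline K_n^*\otimes\mathbb Q$. On $K_n$ it is the degree of the polar divisor. For a valuation $v=q\operatorname{ord}_E$ of a finite extension of $K_n$, put
$$a_n(v)=q\bigl(1+\operatorname{ord}_E(dx_1\wedge\dots\wedge dx_n)\bigr).$$
By the Hurwitz formula this depends only on $v|_{K_n}$.

**3.1 Lemma.** *Let $K'/K_n$ be a finite Galois extension, $g\in K'^*\otimes\mathbb Q$, and $v$ a valuation of $K'$. Suppose that $v(\gamma g)\le b$ for a proportion at least $\theta>0$ of the elements $\gamma$ of the Galois group. Then there is $g'\in K_n^*\otimes\mathbb Q$ such that $\operatorname{ht}(g')\le\operatorname{ht}(g)/\theta$, $v(g')\le b$, and $w(g')\ge\min_\gamma w(\gamma g)$ for every valuation $w$.*

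*Proof.* We may assume that $g\in K'$. Let $k$ be the number of such $\gamma$, and let $e_k$ be the $k$th elementary symmetric function of all the $\gamma g$. Exactly one term of $e_k$ has least value under $v$. So $e_k\ne0$ and $v(e_k)\le kb$. Also $\operatorname{ht}(e_k)\le[K':K_n]\operatorname{ht}(g)$. Take $g'=e_k^{1/k}$. ∎

**3.2 Lemma.** *Given $n$, $d\ge1$ and $\epsilon$ there is $c>0$ with the following property. Let $g\in K_n^*\otimes\mathbb Q$ have height at most $d$, and put $h(v)=a_n(v)+v(g)$. If $h\ge\epsilon$ on all integral valuations, then $h(v)\ge c\,v(x_1)$ whenever all the $v(x_i)$ are nonnegative.*

*Proof.* For $n=1$ take $c=\epsilon$. For $n>1$ put $K=K_{n-1}$ and $z=x_n$. Heights below are taken over $K$. Write $g^m=f_1/f_2$, where $m\ge2$ and the $f_i$ are coprime polynomials of degree at most $md$. Factor
$$g=g_0\prod(z-\alpha_i)^{-\mu_i}$$
with $\alpha_i\in\overline K$ distinct, and call $\alpha_i$ a pole if $\mu_i>0$. Then $\sum|\mu_i|\le2d$. Summing over the poles only, $\sum\mu_i\le d$, and $\sum\mu_i\operatorname{ht}(\alpha_i)\le d$ by Gauss's lemma. The hypothesis at $z=\alpha_i$ and at $z=\infty$ gives $\mu_i\le1-\epsilon$ and $\sum_{\text{all }i}\mu_i\ge1+\epsilon$.

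Let $w$ be a valuation of $K$, extended to $\overline K$. A valuation of $K(z)$ over $w$ is residually transcendental. It is therefore the restriction of a Gauss valuation
$$w_{\alpha,\rho}\Bigl(\sum c_k(z-\alpha)^k\Bigr)=\min\bigl(w(c_k)+k\rho\bigr),\qquad\alpha\in\overline K,\ \rho\in\mathbb Q.$$
This depends only on the disc $\{\beta: w(\beta-\alpha)\ge\rho\}$, and
$$h(w_{\alpha,\rho})=a_{n-1}(w)+w(g_0)+\rho-\sum\mu_i\min\bigl(\rho,w(\alpha-\alpha_i)\bigr).$$
As a function of $\rho$, this is piecewise linear with slopes bounded by $1+2d$, and it tends to $+\infty$ as $\rho\to-\infty$. Call a disc *heavy* if the $\mu_i$ of the poles in it have sum at least one. The disc is heavy wherever the left derivative is negative.

*Step 1. There is $\epsilon'>0$, depending only on $d$ and $\epsilon$, such that $h(w_{\alpha,\rho})\ge\epsilon'$ whenever $w|_K$ is integral.*

Replace $\rho$ by the leftmost minimum on $(-\infty,\rho]$, so that the disc is heavy. Its conjugates under the decomposition group of $w$ are disjoint and heavy, so there are at most $d$ of them. Take for $\alpha$ the average of the poles in the disc. It lies in the disc and is fixed by its stabiliser. So $w$ has ramification index $e\le d$ in $K(\alpha)/K$.

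Put $q_0=\lceil2(1+2d)/\epsilon\rceil$. Choose integers $p$ and $1\le q\le q_0$ with $|qe\rho-p|\le1/q_0$. The valuation $qe\,w_{\alpha,p/qe}$ is integral on $K(z)$, so
$$\epsilon\le qe\,h(w_{\alpha,\rho})+\epsilon/2.$$
Take $\epsilon'=\epsilon/(2dq_0)$.

*Step 2. We choose a centre and a radius of bounded height.*

Let $v$ be as in the statement. We may assume that $v(x_1)>0$, so $v=w_{\alpha,\rho}$ with $\rho\ge0$ and $w(\alpha)\ge0$. Replace $\rho$ by the leftmost minimum on $[0,\rho]$. This does not change $v(x_1)$ or increase $h(v)$. Put $\theta=\epsilon/(3d^2)$. We claim that there are $\alpha$ and $u$ in $\overline K$, of bounded height, such that:

- $\alpha$ and a proportion at least $\theta$ of its conjugates lie in the disc;
- $w(u)=\rho$, and a power of $u$ lies in $K^*$.

If $\rho=0$, take $\alpha=0$ and $u=1$. Otherwise the disc is heavy. Give an ordered pair $(\alpha_i,\alpha_j)$ of distinct poles the mass $\mu_i\mu_j$. As $\mu_i\le1-\epsilon$, the pairs inside the disc have total mass at least $\epsilon$.

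For a Galois orbit $O$ of pairs, let $m_O$ be its mass and $\theta_O$ the proportion inside the disc, and put $t_O=1+\operatorname{ht}\alpha_i+\operatorname{ht}\alpha_j$. Then $\sum m_O\theta_O\ge\epsilon$ and $\sum m_Ot_O\le3d^2$. So some orbit has $\theta_O\ge\theta t_O$, whence $\theta_O\ge\theta$ and $t_O\le1/\theta$. Choose $(\alpha,\beta)$ in this orbit and inside the disc. By (3.1), applied to $1/(\alpha-\beta)$, some element of $K^*\otimes\mathbb Q$ of bounded height has value at most $-\rho$. Take for $u$ a suitable power of it, with exponent in $[-1,0)$.

*Step 3. We descend to $K$.*

Let $K'/K$ be a finite Galois extension containing $\alpha$ and $u$. Let $\mathfrak f_i\subset K'$ be the $\mathbb C$-span of the coefficients of the polynomial $f_i(\alpha+uT)\in K'[T]$. For a valuation $w'$ of $K'$ put
$$\hat h(w')=h(w'_{\alpha,w'(u)})=a_{n-1}(w')+w'(u)+\tfrac1m\bigl(w'(\mathfrak f_1)-w'(\mathfrak f_2)\bigr).$$
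On a log resolution, $\hat h$ is the log discrepancy function of a normal crossings divisor. Its coefficients are less than one, as $\hat h>0$.

Choose $g_i\in\mathfrak f_i$ general and put $G=u(g_1/g_2)^{1/m}$. Adding $2/m\le1$ times the moving part of $\operatorname{div}g_2$ keeps all log discrepancies nonnegative. Hence
$$a_{n-1}(w')+w'(G)\ge\hat h(w')/2\qquad\text{for all }w'.$$
At the finitely many conjugates of $w$, the left side equals $\hat h(w')$. So $a_{n-1}(w)+w(\gamma G)=h(v)$ whenever $\gamma\alpha$ lies in the disc.

Now $\operatorname{ht}(g_i)\le md(1+\operatorname{ht}\alpha+\operatorname{ht}u)$, so $G$ has bounded height. By (3.1) and Step 1 there is $g'\in K^*\otimes\mathbb Q$ of bounded height whose function $h'$ is at least $\epsilon'/2$ on integral valuations and satisfies $h'(w)\le h(v)$. We conclude by induction. ∎

**3.3 Lemma.** *Given $n$, $d$ and $\epsilon$ there is $C$ with the following property. Let $(X,\Delta)$ be a projective $\epsilon$-lc pair of dimension $n$ with $K_X+\Delta$ semiample. Let $X\dashrightarrow V$ be a birational contraction to a $\mathbb Q$-factorial klt variety. Suppose that $H$ is very ample on $V$, $H^n\le d$ and $H-(K_V+2\Delta_V)$ is ample. Then $a_V\le C\,a_{X,\Delta}$.*

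*Proof.* Fix $v$, and choose $0\le G\sim_{\mathbb Q}K_X+\Delta$ with $v(G)=0$. Put $h=a_{X,\Delta-G}=a_{V,\Delta_V-G_V}$. Then $h\ge\epsilon$ on integral valuations, and $h(v)=a_{X,\Delta}(v)$.

By Nadel vanishing, $\mathcal J(V,2\Delta_V)\otimes\mathcal O_V((n+1)H)$ has a nonzero section $s_1$. As $v(s_1)\ge2v(\Delta_V)-a_V(v)$,
$$a_V(v)\le2\bigl(a_V(v)-v(\Delta_V)\bigr)+v(s_1)\le2h(v)+v(s_1).$$
Add general sections $s_0,s_2,\dots,s_n$ of $(n+1)H$. They define a finite map $V\to\mathbb P^n$ of degree $e\le(n+1)^nd$. With $x_i=s_i/s_0$ we have $v(x_i)\ge0$ and $v(x_1)=v(s_1)$.

We may write $h(w)=a_n(w)+w(g)$ with $g\in\mathbb C(V)^*\otimes\mathbb Q$. The divisor of zeros of $g$ is at most $G_V+(n+1)\operatorname{div}s_0$, so $g$ has bounded height. Apply (3.1) in a Galois closure, with $\theta=1/e$ and $b=v(g)$. We get a function $h'$ as in (3.2), at least $\epsilon/e$ on integral valuations, with $h'(v)\le h(v)$. Thus $v(s_1)\le h(v)/c$. ∎

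## §4 Automorphisms of log terminal singularities

Fix $n\ge1$ and $\epsilon$. Let $\tau$ be a rational constant for which (2.3) holds in dimension at most $n+1$.

**4.1 Lemma.** *Let $W$ be an $\epsilon$-lc variety of dimension at most $n+1$, let $z$ be a closed point, and let $\Theta\ge0$ be $\mathbb Q$-Cartier. If $a_{W,\Theta}(E)\ge\epsilon$ for every divisor $E$ with centre $z$, then $a_{W,\Theta}(E)\ge\tau\operatorname{ord}_E\mathfrak m_z$ for every such $E$.*

*Proof.* Locally $\Theta=\frac1m\operatorname{div}f$. Fix $E$ and put $\mathfrak c=(f)+\mathfrak m_z^l$, where $l>\operatorname{ord}_Ef$. Then $(W,\mathfrak c^{1/m})$ is $\epsilon$-lc everywhere. So is $(W,\Theta')$, where $m\Theta'$ is the average of the divisors of many general elements of $\mathfrak c$. Since $\operatorname{ord}_E\Theta'\ge\operatorname{ord}_E\Theta$, we may apply (2.3) to $\Theta'$. ∎

For a linear automorphism of affine space, the valuation in the next lemma can be taken to be the monomial one that computes the age.

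**4.2 Lemma.** *There is $C=C(n,\epsilon)$ with the following property. Let $X$ be an $\epsilon$-lc affine variety of dimension $n$, and let $\gamma$ be an automorphism of finite order fixing a closed point $x$. Then there are an integer $1\le u\le C$ and a valuation $v$ with $a_X(v)\le C$ such that*
$$\gamma^*f=\exp(2\pi i\alpha)f\quad\Longrightarrow\quad v(f)\equiv u\alpha\pmod{\mathbb Z}$$
*for every nonzero rational function $f$.*

*Proof.* Let $e$ be the order of $\gamma$, put $\theta=\tau/3$, and let $c\le n$ be the log canonical threshold of $\mathfrak m_x$. By (4.1), $c\ge\tau$.

*Step 1. A boundary.* Take general linear combinations of the $e$th powers of eigenfunctions generating $\mathfrak m_x$. They give a log canonical pair $(X,B_0)$, defined by invariant functions, with $v(B_0)\ge c\,v(\mathfrak m_x)$ for all $v$. Put $B=(1-\theta/c)B_0$. Then
$$a_{X,B}\ge(\theta/n)\,a_X,\qquad a_{X,B}(E_0)=\theta\operatorname{ord}_{E_0}\mathfrak m_x,\tag{4.2.1}$$
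where $E_0$ computes $c$. By (4.1), some divisor $E_1$ with centre $x$ has $a_{X,B}(E_1)<\epsilon$.

*Step 2. A divisor.* Let $\gamma$ act on $X\times\mathbb A^1$, multiplying the coordinate $s$ by $\exp(2\pi i/e)$, and let $\mathcal X$ be the quotient. The action is free where $s\ne0$. Put $t=s^e$. Let $S$, $\ell$ and $z$ be the images of $X\times0$, $x\times\mathbb A^1$ and $(x,0)$. Then $\operatorname{div}t=eS$, and $t$ is a coordinate on $\ell$. The equations of $B$ define a divisor $\mathcal B$, and $(\mathcal X,S+\mathcal B)$ is purely log terminal. Write $a$ for its log discrepancy.

Among divisors $F$ with centre $z$, consider the ratio $(\epsilon-a(F))/\operatorname{ord}_Ft$. The blow up of $E_1\times0$ shows that it takes a positive value. As $a$ is nonnegative with bounded denominators, the ratio has a maximum $\lambda>0$. Let $F$ attain it, and put
$$u=\operatorname{ord}_Ft,\qquad\Theta=\mathcal B+(1-\lambda e)S.$$
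Every divisor with centre $z$ has log discrepancy at least $\epsilon$ for $\Theta$, with equality for $F$.

Extend $\operatorname{ord}_F$ to $X\times\mathbb A^1$ and let $v$ be the restriction to $X$. If $f$ is as in the statement, then $fs^{-e\alpha}$ is invariant. Since $s$ has value $u/e$, we get $v(f)\equiv u\alpha$. Also $a_{X,B}(v)\le a(F)\le1$, as one sees on the product of $\mathbb A^1$ with a resolution extracting $v$. So $a_X(v)\le n/\theta$. It remains to bound $u$.

*Step 3. Removing $S$.* The positive part of $\Theta$ gives a klt pair for which $F$ has log discrepancy at most $\epsilon$. By [BCHM] there is a birational morphism $W\to\mathcal X$ with exceptional locus $F$ and $-F$ relatively ample. Let $z'$ be the point over $z$ on the strict transform of $\ell$.

A klt pair has only finitely many exceptional divisors of log discrepancy at most one. So $F$ is invariant under scaling $s$, and the ideal $\mathfrak b=\{\operatorname{ord}_F\ge mu\}$ is homogeneous. If $fs^k\in\mathfrak b$ and $f(x)\ne0$, then $k\ge em$. Hence $\mathfrak b\mathcal O_\ell=(t^m)$. For $m$ sufficiently divisible, $\mathfrak b\mathcal O_W=\mathcal O_W(-muF)$, so $t^m$ generates this sheaf at $z'$. Therefore $z'$ lies on $F$ and not on the strict transform of $S$.

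Replace $W$ by a small neighbourhood of $z'$. The log pullback $\Theta_W$ is now effective and $\mathbb Q$-Cartier, and $(W,\Theta_W)$ is klt. The variety $W$ is $\epsilon$-lc: along $F$ by Step 2, and elsewhere because it is étale locally $X\times\mathbb G_m$. By (4.1), the triple $(W,\Theta_W,\mathfrak m_{z'}^{2\theta})$ is klt.

*Step 4. Connectedness.* Suppose that $u\ge1/\theta$. Let $I$ be the ideal of $\ell$ in $W$, so that $\mathfrak m_{z'}=(t)+I$. For $0\le\xi\le2\theta$, the triple $(W,\Theta_W,t^\xi I^{2\theta-\xi})$ is not klt at $z'$. If $\xi\ge\theta$ this is witnessed by $F$. If $\xi\le\theta$ it is witnessed by $E_0\times\mathbb G_m$, by (4.2.1).

On a log resolution, let $\mathfrak m_{z'}$, $t$ and $I$ cut out $G$, $G+G_1$ and $G+G_2$. Then $G_1$ and $G_2$ are disjoint. By Step 3, every divisor of coefficient at least one in the log pullback is a component of $G_1$ or $G_2$. By the connectedness theorem [KM, 5.48], their union meets the fibre over $z'$ in a nonempty connected set. So this set meets exactly one of $G_1$ and $G_2$. Each alternative is a closed condition on $\xi$. The first holds at $\xi=2\theta$ and the second at $\xi=0$. This disconnects the interval, so $u<1/\theta$. ∎

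**4.3 Lemma.** *Let $W$ be an $\epsilon$-lc variety of dimension $n$ and let $w$ be a closed point. Let $y\mapsto D(y)$ be a homomorphism from a lattice $\Lambda$ to the group of $\mathbb Q$-Cartier Weil divisors. Let $\chi\colon\Lambda\to\mathbb Q/\mathbb Z$ be a character which vanishes whenever $D(y)$ is Cartier at $w$. Then there are an integer $1\le u\le C$ and an integral valuation $v$ with $a_W(v)\le C$ and $v(D(y))\equiv u\chi(y)$ for all $y$.*

*Proof.* Let $\Lambda_0$ be the sublattice where $D(y)$ is Cartier at $w$. Near $w$, take the index one cover defined by $\bigoplus_{\Lambda/\Lambda_0}\mathcal O_W(D(y))$. It is étale in codimension one, hence $\epsilon$-lc, and it has a single point over $w$. The pullback of $D(y)$ is the divisor of a rational function $f_y$. The character $\chi$ gives a deck transformation which multiplies $f_y$ by $\exp(2\pi i\chi(y))$. Apply (4.2) and restrict the valuation to $W$. The restriction is integral, by the case $\alpha=0$. ∎

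## §5 Nef models of adjoint divisors

In this section $V$ is a fixed $\mathbb Q$-factorial projective klt variety of dimension $n$. The following notion is modelled on the potentially klt pairs of Choi and Park [CP].

**5.1 Definition.** An $\mathbb R$-divisor $L$ is **log terminal** if $L-K_V$ is pseudo-effective and $\sigma_v(L-K_V)\le(1-c)a_V(v)$ for some $c>0$ and all $v$. It is **adjoint** if a positive multiple is log terminal.

Suppose that $L$ is log terminal. By (2.5.3), for every ample $H$ there is a klt pair with $K_V+\Gamma\sim_{\mathbb R}L+H$. If $D$ is pseudo-effective, then $L+\eta D$ is log terminal for small $\eta>0$. If $V\dashrightarrow W$ has $\phi_v(L)\ge0$ for all $v$, then $(*)$ gives
$$a_W(v)-\sigma_v(L_W-K_W)\ge c\,a_V(v).\tag{5.1.1}$$
In particular $L_W$ is log terminal.

**5.2 Lemma.**

1. *If $N$ is Cartier and $(4n+1)N$ is log terminal, then $N$ is nef.*
2. *If $L$ is pseudo-effective and log terminal, and the $N_i$ are nef and Cartier, then $\sigma_v(L+\sum b_iN_i)$ is independent of the numbers $b_i\ge2n+1$.*

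*Proof.* Recall that a negative extremal ray of a klt pair contains a curve $C$ with $(K_V+\Gamma)\cdot C\ge-2n$ [Ka].

If (1) fails, there is an ample $\mathbb R$-divisor $H$ such that $(4n+1)N+2H$ is nef and vanishes on an extremal ray. Choose a klt pair with $K_V+\Gamma\sim_{\mathbb R}(4n+1)N+H$. The ray is negative for this pair, and every curve in it has $(K_V+\Gamma)\cdot C=\frac12(4n+1)N\cdot C<-2n$. This is a contradiction.

For (2), choose a klt pair with $K_V+\Gamma\sim_{\mathbb R}L+H$. By [BCHM] an MMP with scaling for the big divisor $L+H+(2n+1)\sum N_i$ terminates. By the bound on lengths, each step is trivial for every $N_i$. So the $N_i$ stay nef and Cartier, and $(V,\Gamma)$ stays klt. The result is a nef model of every $L+H+\sum b_iN_i$, and $\phi_v(N_i)=0$. Now let $H\to0$. ∎

**5.3 Lemma.** *If $L$ is pseudo-effective, then for every $C$ the set*
$$\{\sigma_v(L): v\text{ integral},\ a_V(v)\le C\}$$
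*has countable closure.*

*Proof.* Take $Y$ and $\mathfrak a_m$ as in (2.5). Enlarging $C$, we may assume that it is an integer and that $a_Y(v)\le C$. All these data are defined over a countable field. Let $J$ be the scheme of $2C$-jets of $Y$ over that field. It is a countable Noetherian space. Let $J_{m,e}\subset J$ be the constructible set of jets which extend to an arc along which $\mathfrak a_m$ has order exactly $e$.

Let $v=q\operatorname{ord}_E$, with $E$ on a smooth model $Y'\to Y$. Take an arc on $Y'$ with contact order $q$ at a very general point of $E$. The Jacobian has order $k=a_Y(v)-q$ along this arc. By [DL, 3.4], every arc on $Y$ with the same $2C$-jet as its image lifts to an arc with the same $(2C-k)$-jet. As $2C-k\ge q$, we obtain a point $\gamma_v\in J$ which lies in $J_{m,e}$ exactly when $e=v(\mathfrak a_m)$.

Suppose that $\sigma_{v_i}(L)\to\beta$. After passing to a subsequence, there is a point $\gamma\in J$ such that every subsequence of the $\gamma_{v_i}$ has closure $\overline{\{\gamma\}}$. For each $m$ the integers $v_i(\mathfrak a_m)$ are bounded. By constructibility they are eventually equal to the unique $e_m$ with $\gamma\in J_{m,e_m}$. By (2.5.2), $\beta=\lim e_m/m$. So $\gamma$ determines $\beta$. ∎

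Now let $D_1,\dots,D_k$ be pseudo-effective Cartier divisors and put $D(x)=\sum x_iD_i$. Let $\Pi\subset\mathbb R^k_{\ge0}$ be a rational polyhedral cone such that $D(x)$ is adjoint for every nonzero $x\in\Pi$. We write $\sigma_v(x)$ and $\phi_v(x)$ for the values on $D(x)$.

The point of the next proof is to bound Cartier indices along an MMP. Kim [Ki] combined such a bound with diminished multiplier ideals to prove termination. Index covers and residues of discrepancies are also used by Hacon and Wang [HW].

**5.4 Lemma.** *Every nonzero $x\in\Pi$ is a positive combination of nonzero integral points $y_i\in\Pi$ such that the $D(y_i)$ have a common nef model $W$. Moreover $\phi_v=0$ whenever $\phi_v(x)=0$.*

*Proof.* Rescale $x$ so that $L=D(x)$ is log terminal. Let $\Lambda$ be the lattice of integral points in the smallest rational subspace containing $x$. Then $\Pi$ contains a ball $x+\mathbb B$ about $x$ in $\Lambda_{\mathbb R}$.

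*Step 1. Approximate models.* Fix an ample $H$ and let $V\dashrightarrow W_j$ be the result of an MMP for $L+H/j$. Write $\phi^j_v$ for its linear function, and put $\psi^j_v=\sigma_v-\phi^j_v$. By $(*)$, the function $\psi_v^j$ is nonnegative and convex on $\Pi$.

Since $\phi^j_v(H)\le0$, we have $\phi^j_v(x)\ge\sigma_v(L+H/j)$. The right side is positive unless $V\dashrightarrow W_j$ is an isomorphism at the generic point of the centre of $v$. This gives the last assertion for every $W_j$. By (2.5.2) it also gives numbers $\eta_j\to0$ with
$$\psi^j_v(x)\le\eta_j\,a_V(v)\qquad\text{for all }v.\tag{5.4.1}$$
On $x+\mathbb B$ we have $\phi^j_v\le\sigma_v\le C_1a_V(v)$ for some constant $C_1$. As $\phi^j_v(x)\ge0$, it follows that
$$|\phi^j_v|\le C_1a_V(v)\ \text{ on }\mathbb B,\qquad\psi^j_v\le2C_1a_V(v)\ \text{ on }x+\mathbb B.\tag{5.4.2}$$
By (5.1.1), $a_{W_j}\ge c\,a_V$. So the $W_j$ are all $\epsilon$-lc for one $\epsilon>0$.

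*Step 2. There is an integer $I$ such that, for infinitely many $j$, the divisor $I\,D(y)_{W_j}$ is Cartier for all $y\in\Lambda$.*

Suppose not. Then there are points $w_j\in W_j$ at which the groups $G_j\subset\operatorname{Hom}(\Lambda,\mathbb R/\mathbb Z)$ of characters allowed in (4.3) have orders tending to infinity. So there are nonzero elements of $G_j$ tending to zero, and we may assume that their directions converge. The limits of sequences $\chi_j\in G_j$ form a closed subgroup of the torus. Taking multiples of these small elements shows that it has positive dimension. It therefore contains the image of $\mathbb R\xi$ for some nonzero $\xi\in\Lambda^*=\operatorname{Hom}(\Lambda,\mathbb Z)$. By the choice of $\Lambda$, we have $\xi(x)\ne0$.

Fix $s\in\mathbb R$ and choose $\chi_j\to s\xi$. By (4.3) there are integers $1\le u_j\le C$ and integral valuations $v_j$ with $a_V(v_j)\le C/c$ such that
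$$\phi^j_{v_j}|_\Lambda\equiv-u_j\chi_j\pmod{\Lambda^*}.$$
Here we used that $D(y)$ is Cartier on $V$. By (5.4.2), along a subsequence $u_j=u$ and $\phi^j_{v_j}|_\Lambda\to\phi$. By (5.4.1), $\phi(x)$ lies in a countable set $\Xi$ given by (5.3), which does not depend on $s$. Thus $us\,\xi(x)\in\Lambda^*(x)-\Xi$. This can hold for only countably many $s$, a contradiction.

*Step 3. Diophantine approximation.* Put $T=(4n+1)I$ and fix a small $\beta>0$. The image of the ray through $x$ is dense in $\Lambda_{\mathbb R}/\Lambda$. So there are points $y_i=q_ix+z_i\in\Lambda$, with $q_i\ge2$ and $z_i\in\beta\mathbb B$, such that $0$ is a positive combination of the $z_i$. Then $x$ is a positive combination of the $y_i$, and $y_i\in\Pi$.

Take $W=W_j$ as in Step 2, with $j\gg0$. Convexity, (5.4.1) and (5.4.2) give
$$\psi_v(y_i)\le3\beta C_1a_V(v),\qquad\psi_v(Ty_i-x)\le3T\beta C_1a_V(v).$$
For $\beta$ small, the second inequality, $(*)$ and (5.1.1) show that $T\,D(y_i)_W$ is log terminal. By (5.2.1), $D(y_i)_W$ is nef.

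For a prime divisor $E$ on $V$, the first inequality gives $\phi_E(y_i)>-1/I$. But $\phi_E(y_i)\in\frac1I\mathbb Z$, so it is nonnegative. By the negativity lemma, $\phi_v(y_i)\ge0$ for all $v$. ∎

The passage from one model to finitely many follows the usual pattern of Shokurov's polytopes, as in [BCHM].

**5.5 Lemma.** *The cone $\Pi$ is a finite union of rational polyhedral cones, on each of which the divisors $D(x)$ have a common nef model.*

*Proof.* It suffices to find such a cover with every $\sigma_v$ linear on each cone. Indeed, (5.4) gives a nef model for a point in the relative interior of the cone. The function $\sigma_v-\phi_v$ is linear, nonnegative and zero at that point, so it vanishes on the cone.

We argue by induction on $\dim\Pi$. By compactness it suffices to cover a neighbourhood of a nonzero $x\in\Pi$. Take $y_i$ and $W$ from (5.4), and rescale so that $L=D(x)$ is log terminal and each $N_i=D(y_i)_W$ is Cartier. Let $e_l$ be integral generators of $\Pi$, and let $z$ range over their convex hull.

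For some $\eta>0$, all the divisors $L_W+\eta D(z)_W$ are log terminal. As $L_W$ is a positive combination of the $N_i$, (5.2.2) gives an integer $b$ such that
$$\sigma_v\Bigl(D(z)_W+\sum b_iN_i\Bigr)$$
is independent of $b_i\ge b$. Enlarging $b$, the last assertion of (5.4) gives $\phi_v(z+\sum b_iy_i)\ge0$ for all $v$, since only the finitely many exceptional divisors of a common resolution need to be checked. So equality holds in $(*)$.

Let $\Pi'$ be generated by the $y_i$ and the points $e_l+b\sum y_i$. It is a neighbourhood of $x$ in $\Pi$, and we have shown that
$$\sigma_v(x'+sy_1)=\sigma_v(x')+s\,\sigma_v(y_1)\qquad(x'\in\Pi',\ s\ge0).$$
Every point of $\Pi'$ has the form $x'+sy_1$ with $x'$ in a proper face. Apply induction to the faces. ∎

## §6 Ample models in bounded families

A divisor which is nef on the generic fibre of a family is, a priori, nef only on very general fibres. The following lemma will allow us to pass to an open set.

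**6.1 Lemma.** *Let $(W,\Gamma)$ be a projective klt pair of dimension $n$, let $A$ be very ample and let $L$ be Cartier. Suppose that $A-L$ and $A-(K_W+\Gamma)$ are ample. If an extremal ray $R$ is negative for both $K_W+\Gamma$ and $L$, then $L$ fails to be pseudo-effective on some subvariety of degree at most $C(n)A^n$.*

*Proof.* Let $W\to Z$ contract $R$. Call a closed set *thin* if it is finite over $Z$. Fix a rational $0<\delta\le1$ with $(L+\delta A)\cdot R<0$. We construct log pairs $(W_i,\Gamma_i)$ of decreasing dimension, finite over $W$ and not thin, such that:

- the non-klt locus is thin, and $-(K_{W_i}+\Gamma_i)$ is ample over $Z$;
- $k_iA-(K_{W_i}+\Gamma_i)$ is ample, where $k_i=1+3i(n+1)$;
- $\deg W_{i+1}\le(k_{i+1}+n)^n\deg W_i$.

We start with $(W,\Gamma)$. It is enough to continue the construction whenever $L$ is pseudo-effective on $W_i$. In that case choose $0\le G\sim_{\mathbb Q}2L+\delta A$ on $W_i$.

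We claim that the non-klt locus of $\Gamma_i+(n+1)G$ is not thin. The argument is that of [Ka]. Suppose that it is thin. For $m\le n+1$, the divisor $mL-(K_{W_i}+\Gamma_i+(n+1)G)$ is ample over $Z$. Nadel vanishing and thinness then show that the higher direct images of $mL$ on $Z$ vanish. Let $F$ be a fibre component of the largest dimension $e\ge1$. Then $H^e(F,mL)=0$. By duality, $H^0(F',K_{F'}-mL)=0$ on a resolution $F'$, for $1\le m\le e+1$. But $-L$ is big and nef on $F'$, so this dimension is a polynomial of degree $e$ in $m\ge1$. This proves the claim.

Let $t\in(0,n+1]$ be the least number for which the non-klt locus of $\Gamma_i+tG$ is not thin. The non-lc locus is thin, as it lies in the non-klt locus for a slightly smaller $t$. Choose a log canonical centre $W'$ which is minimal among those that are not thin, and let $W_{i+1}$ be its normalisation. Then (2.4), with a small multiple of $A$, gives $\Gamma_{i+1}$ with the first two properties.

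The pair $(W_i,\Gamma_i)$ is klt at the generic point of $W'$. Decrease $t$ slightly, and add a small multiple of general ample divisors containing $W'$. This makes $W'$ an irreducible component of the non-klt locus. By Nadel vanishing that locus is cut out by sections of $(k_{i+1}+n)A$. Bézout's theorem gives the third property. ∎

**6.2 Lemma.** *Given $n$, $r$ and $\epsilon$ there is $r'$ with the following property. Let $(V,\Gamma)$ be a $\mathbb Q$-factorial $\epsilon$-lc pair of dimension $n$, with $V$ embedded in projective space with degree at most $r$. Let $D_1,\dots,D_r$ be pseudo-effective divisors, each a difference of effective integral divisors of degree at most $r$. Let $\beta_i,b\in[0,r]$ be rational and put $Q=\sum\beta_iD_i$. Suppose that $Q-K_V$ is pseudo-effective and that*
$$K_V+\Gamma\sim_{\mathbb Q}Q+b(Q-K_V)$$
*is big. Then the ample model of $K_V+\Gamma$, with its ample divisor, is $r'$-tame.*

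*Proof.* Otherwise there is a sequence $(V_j,\Gamma_j)$ whose ample models $(X_j,P_j)$ are not $j$-tame. Put $L_j=Q_j+b_j(Q_j-K_{V_j})$.

After passing to a subsequence, $\beta_{ij}\to\beta_i$ and $b_j\to b$. We may also assume that the $V_j$, with their divisors, are the fibres of one family over points $s_j$ of a variety $S$, and that every subsequence of the $s_j$ is dense. We are free to discard finitely many $j$ and to replace $S$ by a finite cover of an open subset. Let $V$ be the geometric generic fibre, with limit divisors $Q$ and $L$. As $\overline{\mathbb C(S)}\simeq\mathbb C$, §5 will apply to it.

*Step 1. $V$ is $\mathbb Q$-factorial and klt.* Take a log resolution $\pi\colon Y\to V$ with reduced exceptional divisor $\Sigma$. Let $V'\to V$ be a $\mathbb Q$-factorial good minimal model of $(Y,(1-\epsilon/2)\Sigma)$ over $V$, and spread it out. Since $V_j$ is $\epsilon$-lc, the negativity lemma shows that $V'_j\to V_j$ is small. Since $V_j$ is $\mathbb Q$-factorial, it is an isomorphism. Hence $V'=V$.

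*Step 2. The $D_i$ and $Q-K_V$ are pseudo-effective, and $L$ is log terminal.* Add a fixed multiple of the hyperplane class to $\Gamma_j$, with small general coefficients, so that the log canonical divisor becomes ample. Then (3.3) gives $v(\Gamma_j)\le(1-c)a_{V_j}(v)$, with $c>0$ independent of $j$.

Spread out $Y$, and put $M_m=\lceil m\pi^*(L-K_V)\rceil+kA$ as in the proof of (2.5). Fix $m$. For $j\gg0$, (2.5) applied to $L_j-K_{V_j}$ shows that the base ideal $\mathfrak b$ of $|M_m|$ on $Y_j$ is nonzero and satisfies
$$v(\mathfrak b)\le m(1-c)a_{V_j}(v)\qquad\text{for all }v.$$
Over an open subset of $S$, sections commute with base change and $\mathfrak b$ has a simultaneous log resolution. So the same holds on $Y$. Let $m\to\infty$. By lower semicontinuity, $L$ is log terminal. The same argument without the inequality gives the assertions about pseudo-effectivity.

*Step 3. A rational cone.* Put $\beta_i'=0$ if $\beta_i=0$. Otherwise choose a rational $\beta_i'$ with $\beta_i<\beta_i'<(1+1/r)\beta_i$. Then $D_0=\sum\beta_i'D_i-K_V$ is pseudo-effective on $V$, and
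$$L_j=b_jD_0+\sum\bigl((1+b_j)\beta_{ij}-b_j\beta_i'\bigr)D_i.$$
Since $b_j\le r$, the coefficients are nonnegative for $j\gg0$. Rescale the $D_i$ to be Cartier. We have written $L_j=D(x_j)$ with $x_j\to x$ in $\mathbb R^{r+1}_{\ge0}$ and $D(x)=L$.

A point of the orthant near $x$ is a positive multiple of $x+z$, with $z\ge0$ small, so its divisor is adjoint. Hence almost all the $x_j$ lie in a cone $\Pi$ to which (5.5) applies on $V$. After passing to a subsequence,
$$x_j=\sum\gamma_{ij}y_i,$$
where the $\gamma_{ij}$ are positive, rational and bounded, the $D(y_i)$ have a common nef model $W$, and each $N_i=D(y_i)_W$ is Cartier.

Spread out $V\dashrightarrow W$ together with a common resolution. Then $V_j\dashrightarrow W_j$ is a birational contraction which is nonpositive for $K_{V_j}+\Gamma_j$. So the pushforward pair $(W_j,\Gamma'_j)$ is klt, it has the same ample model, and $K_{W_j}+\Gamma'_j\sim_{\mathbb Q}\sum\gamma_{ij}N_i$.

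*Step 4. Closed fibres.* Fix a sufficiently ample $A$ on the family of the $W_j$. Shrinking $S$, we may assume that each $N_i$ is pseudo-effective on every subvariety of a fibre of degree at most $C(n)A^n$. Indeed, these subvarieties form finitely many irreducible flat families. We discard those which do not dominate $S$. On the generic member of any other family $N_i$ is nef, so $kN_i+A$ is big on every member, for all $k\ge0$, by semicontinuity.

By (6.1), no negative extremal ray of $(W_j,\Gamma'_j)$ is negative for an $N_i$. So $K_{W_j}+\Gamma'_j$ is nef, and it defines a birational morphism $W_j\to X_j$. Choose an effective $E$ with $-E$ ample over $X_j$. For small $\eta>0$, the cone of contracted curves is spanned by negative extremal rays of the klt pair $(W_j,\Gamma_j'+\eta E)$. By (6.1) each $N_i$ is nonnegative on these rays. As all $\gamma_{ij}>0$, each $N_i$ is zero on them.

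Now $(\sum\gamma_{ij}N_i)^n>0$, so $P=\sum N_i$ is big and nef on the generic fibre $W$. It is adjoint by (5.1.1). Writing $P$ as an ample divisor plus an effective one, we see that a multiple of $P$ is the log canonical divisor of a klt pair. By the base point free theorem, $P$ defines a birational morphism $W\to X$, and each $N_i$ descends to a nef Cartier divisor on $X$.

Spread this out to a family $\mathcal X\to S$. The morphisms from $W_j$ to $\mathcal X_{s_j}$ and to $X_j$ both contract exactly the curves on which all the $N_i$ vanish. So $X_j=\mathcal X_{s_j}$ and $P_j\sim_{\mathbb Q}\sum\gamma_{ij}N_i$. The $N_i$ are pseudo-effective on $X_j$, and they come from fixed line bundles on $\mathcal X$. Thus the $(X_j,P_j)$ are $r'$-tame for a fixed $r'$, a contradiction. ∎

## §7 From the pseudo-effective threshold back to the ample model

*Proof of (1.6).* We use induction on $n$, the case $n=0$ being trivial. Here "bounded" means bounded in terms of $n$, $\epsilon$ and $d$.

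*Step 1. The threshold.* Let $Y\to X$ be a $\mathbb Q$-factorial terminal model of the pair. We still write $\Delta$ for the log pullback, which is effective. Put $N=K_Y+\Delta$ and
$$L_s=K_Y+s\Delta=(1-s)K_Y+sN.$$
Let $s_0$ be the pseudo-effective threshold. A general connecting rational curve $C$ is free on a resolution and $Y$ is terminal, so $K_Y\cdot C\le-2$. As $L_{s_0}\cdot C\ge0$ and $N$ is big,
$$2/(d+2)\le s_0<1.$$

Since $N$ is big and semiample, [BCHM] applies to $K_Y+\frac s{1-s}N$. So $s_0$ is rational, and for rational $s\in[s_0,1]$ the pair $(Y,s\Delta)$ has a $\mathbb Q$-factorial good minimal model $(Y_s,s\Delta_s)$. It is $\epsilon$-lc, and there is a contraction $f_s\colon Y_s\to Z_s$ with
$$K_{Y_s}+s\Delta_s\sim_{\mathbb Q}f_s^*P_s,\qquad P_s\text{ ample}.$$
The divisor $-K_{Y_s}$ is big over $Z_s$. The morphism $f_s$ is birational exactly when $s>s_0$, and $(Z_1,P_1)=(X,K_X+\Delta)$.

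We have $L_{s_0}\cdot C\le N\cdot C\le d$. So $Z_{s_0}$ is a point, or is connected by rational curves of $P_{s_0}$-degree at most $d$. By (2.2) it carries a $\delta$-lc pair with log canonical divisor $2P_{s_0}$. By induction $(Z_{s_0},P_{s_0})$ is $r$-tame with $r$ bounded.

*Step 2. The size of a step.* By (2.1), $Y_{s_0}$ has a very ample divisor $H$ of bounded degree with $H-f_{s_0}^*P_{s_0}$ and $H+K_{Y_{s_0}}$ ample. Then $(4/s_0)H-(K_{Y_{s_0}}+2\Delta_{s_0})$ is ample. So (3.3) gives
$$a_{Y_{s_0}}\le C_0\,a_{Y,\Delta}$$
with $C_0$ a bounded integer.

Let $\phi^s_v$ be the linear function of $Y\dashrightarrow Y_s$. For $s>s_0$, consider the affine function $u\mapsto\phi^s_v(L_u)-\phi^{s_0}_v(L_u)$. By $(*)$ it is nonpositive at $s_0$ and nonnegative at $s$. So it is nonpositive at $0$, which says that $a_{Y_s}\le a_{Y_{s_0}}$. Hence for all $s\ge s_0$,
$$s_0\,v(\Delta_s)\le a_{Y_s}(v)\le C_0\,a_{Y,\Delta}(v)\le C_0\,a_{Y_s,s\Delta_s}(v).$$
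Put $\eta=s_0/(2C_0)$, which is bounded away from zero. Then
$$a_{Y_s,s'\Delta_s}\ge\tfrac12\,a_{Y_s,s\Delta_s}\qquad(s\le s'\le s+\eta).\tag{7.1}$$

*Step 3. One step.* Suppose that $(Z_s,P_s)$ is $r$-tame, with $A$, $N_i$ and $\beta_i$ as in (1.5). Let $s'=\min(s+\eta,1)>s$. We show that $(Z_{s'},P_{s'})$ is $r'$-tame, with $r'$ depending only on $r$, $n$, $\epsilon$ and $d$. This finishes the proof, because at most $\lceil1/\eta\rceil$ steps lead from $s_0$ to $1$.

By (2.1), $Y_s$ has a very ample divisor $H'$ of bounded degree with $H'-f_s^*A$, $H'-f_s^*P_s$ and $H'+K_{Y_s}$ ample. Let $E_1,\dots,E_k$ be the divisors on $Y$, exceptional over $Y_s$, for which
$$a_{Y_s,s'\Delta_s}(E_l)<a_{Y,s'\Delta}(E_l).$$
The right side is at most one, and $(Y_s,s'\Delta_s)$ is $\epsilon/2$-lc by (7.1). So there is a $\mathbb Q$-factorial model $g\colon V\to Y_s$ extracting exactly the $E_l$, and the log pullback of $s'\Delta_s$ is effective.

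Put $b=s'/s-1\le1/s_0$. Then
$$K_{Y_s}+s'\Delta_s\sim_{\mathbb Q}(1+b)f_s^*P_s-bK_{Y_s},$$
so (2.1) applies to $g$ with a bounded multiple of $H'$. Thus $V$ has a very ample divisor $H$ of bounded degree with $H-g^*H'$ ample.

Compose $g$ with a general projection $Y_s\to\mathbb P^n$. Its ramification divisor contains every $E_l$ and is linearly equivalent to $K_V+(n+1)g^*H'$. So $\sum E_l$ has bounded degree. Each $g^*f_s^*N_i$ is linearly equivalent to a difference of effective divisors of bounded degree, because $A\pm N_i$ are very ample.

Let $\Delta_V$ be the pushforward of $\Delta$ from $Y$. Then
$$K_V+s\Delta_V\sim_{\mathbb Q}Q:=\sum\beta_i\,g^*f_s^*N_i+\sum e_lE_l,$$
where $e_l=a_{Y_s,s\Delta_s}(E_l)-a_{Y,s\Delta}(E_l)$ lies in $[0,2]$ by (7.1). Moreover $Q-K_V\sim_{\mathbb Q}s\Delta_V\ge0$ and
$$K_V+s'\Delta_V\sim_{\mathbb Q}Q+b(Q-K_V).$$

By the choice of the $E_l$, the boundary $s'\Delta_V$ is at most the log pullback of $s'\Delta_s$. So $(V,s'\Delta_V)$ is $\epsilon/2$-lc, and $a_{V,s'\Delta_V}(E)\ge a_{Y,s'\Delta}(E)$ for every prime divisor $E$ on $Y$. It follows that $K_V+s'\Delta_V$ and $L_{s'}$ have the same section ring. In particular $K_V+s'\Delta_V$ is big, with ample model $(Z_{s'},P_{s'})$. Now apply (6.2). ∎

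*Proof of (1.2).* Choose a $\mathbb Q$-divisor $N'$ close to $N$ with $N'-N$ ample and $N'\cdot C\le d+1$. Then $N'$ and $N'-(K_X+\Delta)$ are ample. Perturb $\Delta$ to a rational boundary and add a general ample divisor with small coefficients. We get an $\epsilon/2$-lc pair with $K_X+\Delta'\sim_{\mathbb Q}N'$.

By (1.6), $(X,N')$ is $r$-tame with $r$ bounded. Then $H=(r^2+1)A$ is very ample of bounded degree, and $H-N$ is ample. Finally, adjunction on a general curve section gives
$$\Delta\cdot H^{n-1}\le(H-K_X)\cdot H^{n-1}\le nH^n+2.$$
This bounds the degree of $\operatorname{Supp}\Delta$ when its coefficients are bounded away from zero. ∎

*Proof of (1.3).* Take $N=0$ in (1.2). To recover the theorem of [M], note that a klt Fano pair with $r(K_X+\Delta)$ Cartier is $1/r$-lc, has coefficients in $\frac1r\mathbb Z$, and is rationally connected [Z]. ∎

*Proof of (1.4).* For the first assertion take $N=K_X+\Delta$ in (1.2). Passing to a minimal model does not decrease log discrepancies, and it does not increase the log canonical degree of a general connecting rational curve. So all the minimal models of a given pair satisfy the first assertion with the same $\epsilon$ and $d$. ∎
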